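\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{Sums of $n$ cosines with $n^{o(1)}$ zeros, and a problem of Littlewood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that for every large $n$ there is a set $A$ of $n$ positive integers such that the cosine polynomial $\sum_{k\in A}\cos(kx)$ has at most
$$\exp\big(O(\sqrt{\log n}\,\log\log n)\big)$$
zeros in $[0,2\pi]$. Littlewood asked for the minimum number of zeros in 1968, and the best previous construction had $O((n\log n)^{2/3})$ zeros. Our result shows that the correct exponent in his problem is $0$. In particular, the recent polynomial bounds for Chowla's cosine problem have no counterpart for zeros.
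\end{abstract}

\section{Introduction}

For a finite set $A$ of positive integers, let
$$f_A(x)=\sum_{k\in A}\cos(2\pi kx).$$
This function has mean zero, so it takes both signs. Two classical problems ask how much more is forced by the fact that all of its coefficients equal $1$. Chowla \cite{Chowla} asked how negative $f_A$ must become, and Littlewood \cite{Littlewood} asked how often it must vanish.

The first of these quantities is now known to grow polynomially. Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} proved that $\min f_A\le -|A|^{1/10-o(1)}$, using a structure theorem for graphs whose smallest eigenvalue is close to zero. Bedert \cite{BedertChowla} independently obtained a polynomial bound by Fourier analysis, and the exponent has since been raised to $1/4$ by Shankar \cite{Shankar}. A cosine polynomial with few zeros has constant sign on long arcs. One might therefore expect a local form of these results to give a polynomial bound in Littlewood's problem, which is also discussed in \cite{JMTZ}. In this paper, we show that no such bound holds.

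\subsection{Littlewood's problem}

Let $Z(n)$ be the minimum number of zeros of $f_A$ in $[0,1)$, taken over all sets $A$ of size $n$. Littlewood \cite[Problem 22]{Littlewood} suggested that $Z(n)$ might be $n-1$, or not much less. Forty years later, Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} disproved this with a construction having $n^{5/6+o(1)}$ zeros. Their polynomial is a Dirichlet kernel minus a random cosine polynomial of low degree. Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and Konyagin \cite{Konyagin} independently sharpened the bound for this construction to $O((n\log n)^{2/3})$. To our knowledge, this has remained the best upper bound.

In the other direction, Erd\'elyi \cite{E16,E20} and Sahasrabudhe \cite{Sah} proved that $Z(n)$ tends to infinity, and Bedert \cite{BedertZeros} showed that $Z(n)\ge(\log\log n)^{1-o(1)}$. These results left open whether $Z(n)$ grows like a power of $n$. Our main theorem answers this question.

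\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every sufficiently large $n$. There is a set $A\subseteq\{1,\dots,2n\}$ of size $n$ such that $f_A$ has at most
$$\exp\big(C\sqrt{\log n}\,\log\log n\big)$$
zeros in $[0,1)$, counted with multiplicity. In particular, $Z(n)=n^{o(1)}$.
\end{theorem}

The key ingredient is the construction of a cosine polynomial that stays away from zero outside a set of measure $n^{-1+o(1)}$.

\begin{theorem}\label{thm:large}
For every sufficiently large $n$, there exist $\Lambda=\exp(O(\sqrt{\log n}\,\log\log n))$ and a set $A\subseteq\{1,\dots,2n\}$ of size $n$ with the following properties. The set $A$ is a union of at most $\Lambda$ intervals of integers, and
$$|f_A(x)|\ge \frac{1}{|\sin \pi x|}$$
for all $x\in[0,1]$ outside a set of measure at most $\Lambda/n$.
\end{theorem}

\section{Proof overview and organization}

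As in \cite{BEFL}, we work with $h(x)=2\sin(\pi x)f_A(x)$, to which every interval of $A$ contributes two sines. A long interval contributes a rapidly oscillating sine, which creates many zeros wherever the rest of $h$ is small. So we need the rest of $h$ to change sign almost instantaneously, like a step function.

The natural way to achieve this is to round the Fourier coefficients of a step function randomly. However, a step function of height $a$ with coefficients bounded by $1$ has coefficients of total size at least $a^2$, by Parseval's identity. The rounding error is then of order at least $a$, and it destroys the step function. We overcome this in three phases.

\begin{description}
\item[Phase 1.] We construct a polynomial $W$ with coefficients $\pm1/2$ which is close, in $L^1$, to a smoothed step function of height $a$ whose jumps lie on a grid. Here the rounding is arithmetic rather than random. The ideal coefficients are a Jacobi symbol times a slowly varying weight, and we simulate the weight by a Boolean function of the Legendre symbols that make up the Jacobi symbol. Each error term then has a much shorter period, so its transform is concentrated on a very small part of the circle. This is done in Section~\ref{sec:phase1}.

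\item[Phase 2.] The set where $W$ is small consists of short arcs around the grid points and a few other arcs. We cover it by a step function whose coefficients have total size much less than $a^2$. This function survives random rounding, even if its jumps are resolved down to scale $1/n$. See Section~\ref{sec:phase2}.

\item[Phase 3.] One such polynomial cannot control the region near $x=0$, where $f_A$ has to fall from the value $n$. We use a sequence of them, with growing heights, and replace each frequency by a block of consecutive integers. Each polynomial is responsible for a long range of scales of $x$. This is carried out in Section~\ref{sec:phase3}.
\end{description}

Several ingredients have precedents. Moving a quantization error to a harmless set of frequencies is the principle of noise shaping, see e.g.\ \cite{DD}, although the mechanism in Phase 1 is different. Covering the set where a polynomial is small by a step function with well-chosen signs, and then rounding its coefficients, is a key idea in the construction of flat Littlewood polynomials by Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba \cite{BBMST}. The use of few frequencies on each of many scales is in the spirit of the nonnegative polynomials of Belov and Konyagin \cite{BK}.

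In Section~\ref{sec:zeros}, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:large}. Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:rounding} contains the rounding lemma.

\section{Counting the zeros}\label{sec:zeros}

We write $e(x)=e^{2\pi ix}$. The following standard estimate is used twice.

\begin{lemma}\label{lem:jensen}
Let $P(x)=\sum_j c_je(\lambda_jx)$ be a finite sum with real frequencies $|\lambda_j|\le D$ and $\sum_j|c_j|\le B$. If an interval $I$ contains a point $x_0$ with $|P(x_0)|\ge1$, then $P$ has $O(D|I|+\log B)$ zeros in $I$, counted with multiplicity.
\end{lemma}

\begin{proof}
On the complex disc $|z-x_0|\le2|I|$, we have $|P(z)|\le Be^{4\pi D|I|}$. By Jensen's formula, the disc $|z-x_0|\le|I|$ contains at most $(\log B+4\pi D|I|)/\log2$ zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:large}]
Let $h(x)=2\sin(\pi x)f_A(x)$. An interval $\{k_1,\dots,k_2\}$ of $A$ contributes $\sin((2k_2+1)\pi x)-\sin((2k_1-1)\pi x)$ to $h$. Hence $h$ is a signed sum of at most $2\Lambda$ sines of frequency $O(n)$, and $|h'|=O(n\Lambda)$. Moreover, the set $\mathcal B=\{x\in[0,1]:|h(x)|<2\}$ has measure at most $\Lambda/n$.

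Divide $[0,1]$ into intervals with lengths between $2\Lambda/n$ and $4\Lambda/n$. Each of them contains a point outside $\mathcal B$, so it contains $O(\Lambda)$ zeros of $h$ by Lemma~\ref{lem:jensen}. If an interval contains a zero, then the bound on $h'$ shows that it meets $\mathcal B$ in measure $\Omega(1/(n\Lambda))$. This happens for $O(\Lambda^2)$ intervals. Thus $h$, and therefore $f_A$, has $O(\Lambda^3)$ zeros.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

From now on, $n$ is sufficiently large, all implied constants are absolute, and
$$\ell=\log n,\qquad \eps=\ell^{-20}.$$
Let $\T=\mathbb R/\Z$, and let $\|x\|$ be the distance from $x$ to the nearest integer. For a real function $b$ on $\T$, we write $\widehat b(k)=\int_\T b(x)e(-kx)\,dx$, and we write $\Var(b)$ for its total variation. We ignore the values of step functions at their finitely many discontinuities.

The Fej\'er kernel $F_D(x)=\sum_{|k|\le D}(1-|k|/D)e(kx)$ has integral $1$ and satisfies $0\le F_D(x)\le\min\{D,1/(4D\|x\|^2)\}$. Consequently, for $2\le D\le n$,
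\begin{equation}\label{eq:fejer}
\int_\T\|x\|F_D(x)\,dx=O(\ell/D)\qquad\text{and}\qquad \|b*F_D-b\|_1=O(\Var(b)\,\ell/D).
\end{equation}
If $S$ is an interval of at most $n$ integers, then $|\sum_{k\in S}e(kx)|\le\min\{|S|,1/(2\|x\|)\}$, so this sum has $L^1$-norm $O(\ell)$. We also use Bernstein's inequality \cite{Zygmund}: a trigonometric polynomial $P$ of degree at most $D$ satisfies $\|P'\|_p\le2\pi D\|P\|_p$ for $p\in\{1,\infty\}$.

\medskip\noindent
\textbf{Patterns.} For an even, finitely supported sequence $u:\Z\to\mathbb R$, define
$$h_u(x)=\sin(\pi x)\sum_{k\in\Z}u(k)e(kx)=\sum_{k\ge0}\big(u(k)-u(k+1)\big)\sin((2k+1)\pi x),$$
and let $\var(u)=\sum_{k\in\Z}|u(k+1)-u(k)|$. Then
\begin{equation}\label{eq:var}
|h_u(x)|\le\var(u).
\end{equation}
We call $u$ a \emph{pattern} if it takes values in $\{0,1\}$. If $u$ is a pattern with $u(0)=0$ and $A=\{k>0:u(k)=1\}$, then $h_u(x)=2\sin(\pi x)f_A(x)$.

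The \emph{blow-up} of a pattern $u$ is the pattern $u^\uparrow$ given by $u^\uparrow(3k+j)=u(k)$ for $j\in\{-1,0,1\}$. It satisfies
\begin{equation}\label{eq:blowup}
h_{u^\uparrow}(x)=h_u(3x)\qquad\text{and}\qquad\var(u^\uparrow)=\var(u).
\end{equation}

\section{Cheap functions and rounding}\label{sec:rounding}

Say that an even step function $b:\T\to\mathbb R$ is \emph{$V$-cheap} if there is an even sequence $\rho$, supported on $[-n,n]$, such that $|\widehat b(k)|\le\rho(k)$ for all $|k|\le n$, and
$$\max_k\rho(k)\le\ell^{-2},\qquad\sum_k\rho(k)\le V,\qquad\var(\rho)\le\ell^{12}.$$
In this section, we give examples of cheap functions, and we show that a cheap function can be inserted into any pattern.

\subsection{Three cheap functions}

If $U\subseteq[0,1/2]$ is a finite union of intervals, a \emph{signing} of $U$ is an even step function on $\T$ that takes values $\pm1$ on $U\cup-U$ and vanishes elsewhere.

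\begin{lemma}\label{lem:cheap}
Let $H\ge1$, and let $q$ be an odd integer with $\eps^{-1}\le q\le n$.
\begin{itemize}
\item[(i)] Let $U\subseteq[0,1/2]$ be an interval of length at most $\mu\le1$. Then $U$ has a signing $\tau$ such that $H\tau$ is $\ell^5(H^2\mu+H)$-cheap and $\Var(\tau)=O(\ell^6H^2)$.
\item[(ii)] Let $U\subseteq[0,1/2]$ be a union of $O(\eps q\ell)$ disjoint intervals of length at most $1/q$, and let $H=O(\sqrt q)$. Then $U$ has a signing $\tau$ such that $H\tau$ is $q\ell^{-7}$-cheap and $\Var(\tau)=O(q)$.
\item[(iii)] The conclusion of (ii) also holds for $U=\{x\in[0,1/2]:\|qx-1/2\|\le\eps\}$ and $H=O(\sqrt q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $U$ is partitioned into sets $U_1,\dots,U_\nu$ with $|\widehat{1_{U_j}}(k)|\le\beta(k)$ for all $j$ and $k$. Give each set $U_j\cup-U_j$ an independent random sign. By Hoeffding's inequality and the union bound, some resulting signing $\tau$ satisfies $|\widehat\tau(k)|\le C\sqrt{\nu\ell}\,\beta(k)$ for all $|k|\le n$, where $C$ is an absolute constant. In each case, we take $\rho=CH\sqrt{\nu\ell}\,\beta$ on $[-n,n]$. The bounds on $\Var(\tau)$ follow by counting intervals.

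(i) Split $U$ into $\nu=\lceil\ell^6H^2\mu^2\rceil$ equal intervals, and take $\beta(k)=\min\{\mu/\nu,1/|k|\}$. Then $\max\rho=O(\ell^{-5/2})$ and $\var(\rho)\le2\max\rho$. Also, $\sum\rho=O(H\sqrt\nu\,\ell^{3/2})=O(\ell^{9/2}H^2\mu+\ell^{3/2}H)$.

(ii) Use the given intervals, and take $\beta(k)=\min\{1/q,1/|k|\}$. As $H\sqrt{\nu\ell}=O(q\sqrt\eps\,\ell)$, both $\max\rho$ and $\var(\rho)$ are $O(\sqrt\eps\,\ell)$, and $\sum\rho=O(q\sqrt\eps\,\ell^2)$.

(iii) The set $U$ consists of equally spaced intervals of length $2\eps/q$, together with a half-interval ending at $1/2$. Let the half-interval be one part, and group the others into runs of at most $1/\eps$ consecutive intervals, so that $\nu=O(\eps q)$. Summing a geometric series, we may take $\beta=\alpha\gamma$, where
$$\alpha(k)=\min\{1/\eps,\,1/\|k/q\|\}\qquad\text{and}\qquad\gamma(k)=\min\{2\eps/q,\,1/|k|\}.$$
Cover $[-n,n]$ by disjoint blocks of $q$ consecutive integers. On each block, $\alpha$ has sum $O(q\ell)$ and variation $O(1/\eps)$. The maxima of $\gamma$ on the blocks add up to $O(\ell/q)$, and $\gamma$ has variation $O(\eps/q)$. So on $[-n,n]$, the sequence $\beta$ has maximum at most $2/q$, sum $O(\ell^2)$ and variation $O(\ell/(\eps q))$. Since $H\sqrt{\nu\ell}=O(q\sqrt{\eps\ell})$, we get
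\[\max\rho=O(\sqrt{\eps\ell}),\qquad\sum\rho=O(q\ell^{-15/2}),\qquad\var(\rho)=O(\ell^{23/2}).\qedhere\]
\end{proof}

\subsection{The rounding lemma}

We can only add frequencies that are absent from a pattern, and only remove frequencies that are present. To deal with this, we first multiply $b$ by a square wave $\theta$, which moves its spectrum away from the places where the pattern changes value. The signs introduced by $\theta$ will be harmless.

\begin{lemma}\label{lem:insert}
Let $u$ be a pattern, let $J\ge\max\{1,\var(u)\}$ and $V\ge1$, and let $2\le D\le n$ be an integer. Let $b$ be a sum of at most three $V$-cheap functions. Then there exist a pattern $u'$, a step function $\theta:\T\to\{\pm1\}$ and a real trigonometric polynomial $P$ with the following properties.
\begin{itemize}
\item[(a)] The patterns $u$ and $u'$ differ in $O(V\ell)$ places $k$, all of which satisfy $J<|k|\le2D$.
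\item[(b)] For every $z$, we have $h_{u'}(z)-h_u(z)=\sin(\pi z)\big(P(z)+O(\sqrt V\ell)\big)+O(\ell^{13})$.
\item[(c)] $\|P-\theta b\|_1=O\big((\Var(b)+JV\ell\|b\|_\infty)\,\ell/D\big)$.
\item[(d)] For every $z$, we have $|\sin(\pi z)P(z)|\le\sup_y|\sin(\pi y)b(y)|+O(\|b\|_\infty\ell/D)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho$ be the sum of the majorants of the cheap functions, restricted to $[-D,D]$. For a positive integer $M$, define
$$\theta(z)=\sgn\cos(2\pi Mz),\qquad P=(b*F_D)\cdot(\theta*F_D),\qquad\rho'(k)=\sum_{1\le|j|\le D/M}\frac{\rho(k-jM)}{|j|}.$$
The coefficients of $\theta$ are supported on the nonzero multiples of $M$, and $|\widehat\theta(jM)|\le1/|j|$. Hence $|\widehat P(k)|\le\rho'(k)$ for all $k$. The sequence $\rho'$ is even and supported on $[-2D,2D]$, and
$$\max\rho'\le1/2,\qquad\sum\rho'=O(V\ell),\qquad\var(\rho')=O(\ell^{13}).$$

Let $X$ be the set of integers $k$ such that $|k|\le J$ or $u$ is not constant on $\{k-1,k,k+1\}$. Then $X$ is symmetric and $|X|=O(J)$. Suppose that $M$ is uniformly random in $\{1,\dots,M_0\}$. For fixed $k$ and $j\neq0$, the numbers $k-jM$ are distinct, so $\mathbb E\rho'(k)=O(V\ell/M_0)$. Therefore, we can fix $M=O(JV\ell)$ such that
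$$\sum_{k\in X}\rho'(k)\le1.$$
Now (c) follows from \eqref{eq:fejer}, as $\Var(\theta)=4M$. Property (d) follows from \eqref{eq:fejer} as well, since $|P|\le|b|*F_D$ and $|\sin\pi z|\le|\sin\pi(z-y)|+\pi\|y\|$.

Independently for each positive $k\notin X$, flip both $u(k)$ and $u(-k)$ with probability
$$\rho'(k)+(1-2u(k))\widehat P(k).$$
This number lies in $[0,2\rho'(k)]\subseteq[0,1]$. Call the resulting pattern $u'$. A flip changes $u(k)$ by $1-2u(k)$, so
$$\mathbb Eu'-u=\widehat P+(1-2u)\rho'-\eta,$$
where $\eta$ is supported on $X$ and $\sum_k|\eta(k)|\le2$. In particular, $|h_\eta|\le2$. Since $u$ only changes value between points of $X$, the sequence $(1-2u)\rho'$ has variation at most $\var(\rho')+2$. By \eqref{eq:var},
$$h_{\mathbb Eu'}(z)-h_u(z)=\sin(\pi z)P(z)+O(\ell^{13}).$$

It remains to bound $R(z)=\sum_k(u'(k)-\mathbb Eu'(k))e(kz)$. For fixed $z$, this is a sum of independent bounded random variables with mean zero and total variance $O(V\ell)$. By the Chernoff--Bernstein bound, $|R(z)|=O(\sqrt V\ell)$ with probability at least $1-n^{-2}$. As $R$ has degree at most $2D$, its supremum is at most twice its maximum over $100D$ equally spaced points. So $\|R\|_\infty=O(\sqrt V\ell)$ with probability $1-o(1)$, which gives (b). Finally, (a) holds with probability at least $1/2$ by Markov's inequality.
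\end{proof}

\section{Construction --- Phase 1}\label{sec:phase1}

Let $t=\lceil\log_2\eps^{-3}\rceil$. By the prime number theorem in arithmetic progressions, we can fix distinct primes $p_1,\dots,p_t\in[\eps^{-20},2\eps^{-20}]$ congruent to $1$ modulo $4$. Set
$$Q=p_1\cdots p_t.$$
Then $\log Q=\Theta((\log\ell)^2)$. In particular, $Q$ exceeds every fixed power of $\ell$.

\begin{lemma}\label{lem:seed}
Let $p_0\equiv1\pmod4$ be a prime with $Q<p_0\le\sqrt n$, and let
$$q=p_0Q,\qquad a=\tfrac12\sqrt q,\qquad m=q\lceil4/\eps\rceil.$$
There exist a pattern $v$, supported on $[-m,m]$ and with $v(0)=0$, and an even function $\sigma:\T\to\{\pm1\}$, constant on each arc $|x-j/q|<1/(2q)$ with $j\in\Z$, such that the polynomial
$$W(x)=\sum_{|k|\le m}\big(v(k)-\tfrac12\big)e(kx)$$
satisfies
$$\|W\|_\infty\le Qa\qquad\text{and}\qquad\|W-a\,\sigma*F_m\|_1=O(\eps^2a).$$
\end{lemma}

\begin{proof}
Let $\chi$ be the Jacobi symbol modulo $q$. It is a real, even, primitive character, so Gauss's evaluation \cite{Davenport} gives $\sum_{j\bmod q}\chi(j)e(jk/q)=\sqrt q\,\chi(k)$ for every $k$. Let $\sigma_0$ be the step function equal to $\chi(j)$ on the arc $|x-j/q|<1/(2q)$. Computing its Fourier coefficients, we find that
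\begin{equation}\label{eq:target}
\sqrt q\,(\sigma_0*F_m)(x)=\sum_{|k|\le m}\chi(k)w(k)e(kx),\qquad\text{where }\ w(k)=\Big(1-\frac{|k|}{m}\Big)\frac{\sin(\pi k/q)}{\pi k/q}.
\end{equation}
Obtain $\sigma$ from $\sigma_0$ by replacing the value $0$ with $1$. Then $\|\sigma-\sigma_0\|_1=O(t\eps^{20})$, so it suffices to prove the $L^1$ estimate for $\sigma_0$.

We have $|w(k)|\le1$ and $|w(k+1)-w(k)|=O(1/q)$. Partition $\{1,\dots,m\}$ into $O(\eps^{-4})$ intervals $S$ of length at most $\eps^3q$. The mean of a function $\{\pm1\}^t\to\{\pm1\}$ can be any multiple of $2^{1-t}$ in $[-1,1]$. So for each $S$, we can choose such a function $g_S$ whose mean $\mu_S$ satisfies
$$|\mu_S-w(k)|=O(\eps^3)\qquad\text{for all }k\in S.$$
For $0\le i\le t$, let $\xi_i(k)$ be the Legendre symbol of $k$ modulo $p_i$, with the value $0$ replaced by $1$. These functions are even, and $\xi=\xi_0\xi_1\cdots\xi_t$ agrees with $\chi$ on the integers coprime to $q$. Define the pattern $v$ by $v(0)=0$ and
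$$2v(k)-1=\xi(k)\,g_S\big(\xi_1(k),\dots,\xi_t(k)\big)\qquad\text{for }|k|\in S.$$

Expand $g_S$ as a multilinear polynomial. Its constant term is $\mu_S$, and its other coefficients $c_{S,Y}$ lie in $[-1,1]$. As $\xi_i^2=1$, for $|k|\in S$ we get
\begin{equation}\label{eq:expand}
2v(k)-1=\mu_S\,\xi(k)+\sum_{\emptyset\neq Y\subseteq\{1,\dots,t\}}c_{S,Y}\,\psi_Y(k),\qquad\text{where }\ \psi_Y=\xi_0\prod_{i\in\{1,\dots,t\}\setminus Y}\xi_i.
\end{equation}

The first term of \eqref{eq:expand} is close to the coefficient in \eqref{eq:target}. Indeed, $\mu_S\xi(k)-\chi(k)w(k)$ is $O(\eps^3)$ if $k$ is coprime to $q$. It is $O(1)$ for the other $O(mt\eps^{20})$ values of $k$, and the error at $k=0$ is $O(1)$ too. By Parseval's identity, these differences contribute a polynomial with $L^2$-norm, and hence $L^1$-norm, $O(\eps^3\sqrt m)=O(\eps^2\sqrt q)$.

For the remaining terms, the crucial point is that $\psi_Y$ has a period $q'\le\eps^{20}q$, because $Y$ is non-empty. Write $\psi_Y(k)=\sum_{j\bmod q'}c_je(jk/q')$. Then $\sum|c_j|^2=1$, so $\sum|c_j|\le\sqrt{q'}$, and
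$$\Big\|\sum_{|k|\in S}\psi_Y(k)e(kx)\Big\|_1=O(\sqrt{q'}\,\ell)=O(\eps^{10}\ell\sqrt q).$$
There are $O(\eps^{-7})$ pairs $(S,Y)$, so their total contribution is $O(\eps^3\ell\sqrt q)=O(\eps^2\sqrt q)$. This proves the $L^1$ estimate.

Finally, on $S\cup-S$, the sequence $2v-1$ is the product of $\xi_0$ and a $Q$-periodic function with values $\pm1$. By Gauss's evaluation, the coefficients of $\xi_0$ in the characters $e(jk/p_0)$ have modulus at most $2/\sqrt{p_0}$. Since $p_0$ and $Q$ are coprime, the same bound holds for the coefficients of the product in the characters $e(jk/q)$. Hence
$$\Big|\sum_{|k|\in S}(2v(k)-1)e(kx)\Big|\le\frac{4}{\sqrt{p_0}}\sum_{j\bmod q}\min\Big\{q,\frac1{2\|x+j/q\|}\Big\}=O\big(\sqrt{Qq}\,\ell\big).$$
Summing over $S$ gives $\|W\|_\infty=O(\eps^{-4}\ell\sqrt Q\,a)$, which is at most $Qa$.
\end{proof}

Note that $h_v$ differs from $\sin(\pi x)W(x)$ by a single sine:
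\begin{equation}\label{eq:hv}
h_v(x)=\sin(\pi x)W(x)+\tfrac12\sin((2m+1)\pi x).
\end{equation}

\section{Construction --- Phase 2}\label{sec:phase2}

Next, we show that a cheap function suffices to keep $W$ away from zero.

\begin{lemma}\label{lem:gap}
In the setting of Lemma~\ref{lem:seed}, there is a sum $b_0$ of two $q\ell^{-7}$-cheap functions such that $|b_0|\le9a$, $\Var(b_0)=O(a^3)$, and
$$|W(x)\pm b_0(x)|\ge a/2$$
for both choices of sign and all but finitely many $x\in\T$.
\end{lemma}

\begin{proof}
All functions are even, so we work on $[0,1/2]$. Let $\Phi=a\,\sigma*F_m$ and
$$U_1=\{x\in[0,1/2]:\|qx-1/2\|\le\eps\}.$$
Clearly $|\Phi|\le a$. If $x\notin U_1$, then $\sigma$ is constant within distance $\eps/q$ of $x$, so
$$|\Phi(x)-a\sigma(x)|\le2a\int_{\|y\|\ge\eps/q}F_m(y)\,dy\le\frac{aq}{m\eps}\le\frac a4.$$

Let $E=W-\Phi$, and divide $[0,1/2]$ into $m$ \emph{cells} of length $1/(2m)$. Call a cell $I$ \emph{exceptional} if $\max_I|E|>a/4$. We have $\max_I|E|\le2m\int_I|E|+\int_I|E'|$, and $E$ has degree at most $m$. By Bernstein's inequality,
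$$\sum_I\max_I|E|=O(m\|E\|_1)=O(m\eps^2a).$$
Thus, there are $O(\eps q)$ exceptional cells. On all other cells, $|W|\le5a/4$, and $|W|\ge a/2$ outside $U_1$.

For each exceptional cell $I$, pick a point $x_I\in I$ and a level $\lambda_I\in[3a,4a]$ at distance at least $1$ from $|W(x_I)|$. By Lemma~\ref{lem:jensen}, the polynomials $W\pm\lambda_I$ have $O(\ell)$ zeros in $I$. Hence $\{x\in I:|W(x)|\le\lambda_I\}$ is a union of $O(\ell)$ intervals. Let $U_2$ be the union of these sets over all exceptional cells.

Let $\tau_1$ and $\tau_2$ be the signings of $U_1$ and $U_2$ given by Lemma~\ref{lem:cheap}(iii) and (ii), with $H=2a$ and $H=7a$, respectively. Set $b_0=2a\tau_1+7a\tau_2$. We check the lower bound in four cases.
\begin{itemize}
\item On $U_2$, we have $|W\pm b_0|\ge7a-2a-4a=a$.
\item On the rest of an exceptional cell, $|W\pm b_0|\ge3a-2a=a$.
\item On the part of $U_1$ outside the exceptional cells, $|W\pm b_0|\ge2a-5a/4=3a/4$.
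\item Everywhere else, $b_0=0$ and $|W|\ge a/2$.\qedhere
\end{itemize}
\end{proof}

\section{Construction --- Phase 3}\label{sec:phase3}

In this section, we prove Theorem~\ref{thm:large}. For a small absolute constant $c>0$, let
$$L=\Big\lfloor\frac{c\sqrt\ell}{\log\ell}\Big\rfloor,\qquad K=Q^{25L},\qquad J=K^3,\qquad N=\lfloor n/4\rfloor,$$
and let $T=3^\kappa$ be the largest power of $3$ with $T^L\le N$. Then $\log K=O(c\sqrt\ell\log\ell)$ and $\log T=(1+o(1))c^{-1}\sqrt\ell\log\ell$. We fix $c$ so that $T\ge K^8$. Note that $N<(3T)^L\le T^{L+1}$.

For each $1\le i\le L$, apply Lemmas~\ref{lem:seed} and~\ref{lem:gap} with a prime $p_0\in[Q^{50i-1},2Q^{50i-1}]$. We call the resulting objects $q,a,m,v,W,b_0$ the \emph{data of level $i$}, and we write $a_i$ for $a$ when the level needs to be specified. Thus
$$a_i=\Theta(Q^{25i}).$$
Finally, let
$$r_i=T^{L-i},\qquad\delta_1=Q^{-34},\qquad\delta_2=Q^{-23},\qquad\delta_3=Q^{-7}.$$

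\subsection{Building the pattern}

Start with $u=0$, and perform one \emph{step} for each $r=r_1,r_1/3,r_1/9,\dots,1$, in this order. There are at most $\ell$ steps. Step $r$ belongs to level $i$ if $r=r_i/3^d$ with $0\le d<\kappa$. In step $r$, we first replace $u$ by its blow-up. We then modify $u$ as follows, using the data of level $i$ and $D=\lfloor N/r\rfloor\ge T$.

\begin{description}
\item[Main step ($d=0$).] Add $v$ to $u$. Then apply Lemma~\ref{lem:insert} with
$$b=b_0+Q^{11}a\tau\qquad\text{and}\qquad V=q\ell^{-7},$$
where $\tau$ is the signing of $[\delta_1,\delta_2]$ given by Lemma~\ref{lem:cheap}(i). The function $Q^{11}a\tau$ is $V$-cheap, because $\ell^5(Q^{-1}a^2+Q^{11}a)\le V$.

\item[Auxiliary step ($d\ge1$).] Apply Lemma~\ref{lem:insert} with
$$b=Q^{-5}a\tau\qquad\text{and}\qquad V=Q^{-16}a^2\ell^{-2},$$
where $\tau$ is the signing of $[\frac13-3^{-d}\delta_3,\frac13+3^{-d}\delta_3]$ given by Lemma~\ref{lem:cheap}(i). The function $b$ is $V$-cheap, because $\ell^5(Q^{-17}a^2+Q^{-5}a)\le V$.
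\end{description}

The main step provides the dominant term of its level, and the signing of $[\delta_1,\delta_2]$ makes it overtake the earlier levels abruptly. The factor $\sin(\pi z)$ makes this term vanish at the integers, and the auxiliary steps repair this.

\begin{claim}\label{claim:valid}
Throughout the process, $u$ is a pattern with $u(0)=0$ and $\var(u)\le J$. The final pattern is supported on $[-3N,3N]$.
\end{claim}

\begin{proof}
Blow-ups preserve $\var(u)$, and each step increases it by $O(m+V\ell)=O(K^2/\eps)$. So $\var(u)\le J$ at all times. Also, $m\le J\le D$.

We check that $u$ vanishes on $[-J,J]$ whenever $v$ is added, so that $u+v$ is a pattern. This is clear for level $1$. After a main step, $u(0)=0$. A blow-up turns an interval $[-s,s]$ on which $u$ vanishes into $[-3s-1,3s+1]$, and Lemma~\ref{lem:insert} changes nothing in $[-J,J]$. There are $\kappa$ blow-ups before the next addition, so at that time $u$ vanishes on $[-s,s]$ with $s=\min\{J,(T-1)/2\}=J$.

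The changes made in step $r$ lie in $[-2D,2D]$, and they are subsequently blown up by a total factor of $r$. They end up in the range $|k|\le2Dr+r\le3N$.
\end{proof}

Let $g_r$ be the change in $h_u$ during step $r$, after the blow-up. By \eqref{eq:blowup}, the final pattern $u$ satisfies
$$h_u(x)=\sum_rg_r(rx).$$
In every step, $\|b\|_\infty\le a^2$ and $\Var(b)\le a^5$. In particular, $\|b\|_\infty\ell/D\le1$. In a main step, $|\sin(\pi y)b(y)|=O(a+\delta_2Q^{11}a)=O(a)$ for all $y$. So by Lemma~\ref{lem:insert}(b),(d) and \eqref{eq:hv}, for every real $z$ we have
\begin{equation}\label{eq:sup}
g_r(z)=O(Qa)\ \text{ in a main step,}\qquad g_r(z)=O(a)\ \text{ in an auxiliary step.}
\end{equation}

Call $z$ \emph{good} for step $r$ if $|P(z)-\theta(z)b(z)|\le1$, where $P,\theta,b$ are the functions of that step. We also exclude the finitely many points modulo $1$ at which a step function is discontinuous or Lemma~\ref{lem:gap} fails. For good $z$, Lemma~\ref{lem:insert}(b) and \eqref{eq:hv} give
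\begin{align}
g_r(z)&=\sin(\pi z)\big(W(z)\pm b(z)+O(a/\ell)\big)+O(\ell^{13})&&\text{in a main step,}\label{eq:main}\\
g_r(z)&=\sin(\pi z)\big(\pm b(z)+O(Q^{-8}a)\big)+O(\ell^{13})&&\text{in an auxiliary step.}\label{eq:aux}
\end{align}
Call $x\in[0,1/2]$ \emph{bad} if $r_1x<\delta_1$, or if there is a step $r$, in some level $i$, such that $r_ix\le T$ and $rx$ is not good for step $r$.

\begin{claim}\label{claim:bad}
The set of bad points has measure $O(T^2/n)$.
\end{claim}

\begin{proof}
We have $r_1=T^{L-1}\ge N/T^2$, which deals with the first condition. Consider a step $r$ of level $i$. By Lemma~\ref{lem:insert}(c), the points of $\T$ that are not good have measure $O(K^7\ell/D)$. As $x$ ranges over $[0,T/r_i]$, the point $rx$ runs through at most $T$ periods. So this step contributes measure $O(TK^7\ell/(rD))=O(TK^7\ell/n)$. Summing over at most $\ell$ steps and using $T\ge K^8$ finishes the proof.
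\end{proof}

\subsection{Completing the proof}

\begin{claim}\label{claim:floor}
If $x\in[0,1/2]$ is not bad, then $|h_u(x)|\ge4$.
\end{claim}

\begin{proof}
Let $i$ be the largest index with $r_ix\ge\delta_1$, and let $y=r_ix$. Then $\delta_1\le y<T\delta_1$ if $i<L$, and $\delta_1\le y\le1/2$ if $i=L$. In particular, $rx$ is good for every step $r$ in a level $j\ge i$. Let $a=a_i$, and let $W$ and $b$ belong to the main step of level $i$. We estimate the other steps first.

\emph{Earlier levels.} By \eqref{eq:sup}, the levels $j<i$ contribute $O(Qa_{i-1})=O(Q^{-24}a)$ in total.

\emph{Later levels.} If step $r$ is in a level $j>i$, then $rx<\delta_1$, so the signing $\tau$ of that step vanishes at $rx$. By \eqref{eq:main} and \eqref{eq:aux}, we get $g_r(rx)=O(rx\,Qa_j+\ell^{13})$. The numbers $r$ decay geometrically within a level, and the numbers $r_ja_j$ decay geometrically in $j$. So these steps contribute
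$$O\big(r_{i+1}x\,Qa_{i+1}+\ell^{14}\big)=O\big(Q^{26}ay/T+\ell^{14}\big)=O\big(Q^{-8}a\min\{1,y\}+\ell^{14}\big).$$
In the last equality, we used $y<TQ^{-34}$ and $T\ge Q^{34}$.

\emph{Auxiliary steps of level $i$.} These exist only if $i<L$. Step $r_i/3^d$ is evaluated at $z=y/3^d$, where $|\sin\pi z|=O(\min\{1,y\})$. Its signing is nonzero at $z$ exactly when $y$ is within $\delta_3$ of an integer that is divisible by $3^{d-1}$ but not by $3^d$. In that case, $|\sin\pi z|\ge1/2$. Since $y<T\delta_1$, a positive integer within $\delta_3$ of $y$ is less than $T/3$, so it has this form for exactly one $1\le d<\kappa$.

Combining these estimates with \eqref{eq:main} and \eqref{eq:aux}, and noting that $\ell^{14}=O(Q^{-24}a)$, we obtain
\begin{equation}\label{eq:total}
h_u(x)=\sin(\pi y)\big(W(y)\pm b(y)+O(a/\ell)\big)+\Gamma+O\big(Q^{-24}a+\ell Q^{-8}a\min\{1,y\}\big).
\end{equation}
Here $|\Gamma|\ge Q^{-5}a/2$ if $y$ is within $\delta_3$ of a positive integer, and $\Gamma=0$ otherwise. Moreover, by Lemmas~\ref{lem:seed} and~\ref{lem:gap},
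$$|W(y)\pm b(y)|=\Theta(Q^{11}a)\ \text{ if }\delta_1\le\|y\|\le\delta_2,\qquad a/2\le|W(y)\pm b(y)|\le2Qa\ \text{ otherwise.}$$
We distinguish three cases.
\begin{description}
\item[Case 1.] \emph{$y$ is within $\delta_3$ of a positive integer.} The first term of \eqref{eq:total} is $O(\delta_3Qa+\delta_2Q^{11}a)=O(Q^{-6}a)$. So $\Gamma$ dominates, and $|h_u(x)|=\Omega(Q^{-5}a)$.
\item[Case 2.] \emph{$\|y\|>\delta_3$.} Now $\Gamma=0$, and the first term has size $\Omega(\delta_3a)=\Omega(Q^{-7}a)$. This dominates the error term.
\item[Case 3.] \emph{$\delta_1\le y\le\delta_3$.} Again $\Gamma=0$. If $y\le\delta_2$, the first term has size $\Omega(Q^{11}ay)$, and $Q^{11}y\ge Q^{-23}$. If $y>\delta_2$, it has size $\Omega(ay)$, and $y>Q^{-23}$. Either way, it has size $\Omega(ay+Q^{-23}a)$, which dominates the error term.
\end{description}
In every case, $|h_u(x)|=\Omega(Q^{-23}a)=\Omega(Q^2)$.
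\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $A_0=\{k>0:u(k)=1\}$, where $u$ is the final pattern. By Claim~\ref{claim:valid}, $A_0$ is a union of at most $J$ intervals, and it is contained in $[1,3N]$. As $3N<n$, the set
$$A=A_0\cup\{n+1,\dots,2n-|A_0|\}$$
has exactly $n$ elements. The function $2\sin(\pi x)f_A(x)$ differs from $h_u(x)$ by two sines. By Claim~\ref{claim:floor}, it has absolute value at least $2$ at every point of $[0,1/2]$ that is not bad. By Claim~\ref{claim:bad} and the symmetry $x\mapsto1-x$, the theorem holds with $\Lambda=T^3=\exp(O(\sqrt\ell\log\ell))$.
\end{proof}

\section{Further directions}

Theorem~\ref{thm:main} determines the exponent in Littlewood's problem, but not the order of growth of $Z(n)$. In our construction, each level has to dominate all the earlier ones, so the heights grow exponentially in the number $L$ of levels. On the other hand, each level is used over about $n^{1/L}$ periods. Both quantities enter our bound on the number of zeros, so the method in this form does not go below $\exp(\Omega(\sqrt{\log n}))$. We do not know whether this reflects the truth.

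\begin{question}
Is $Z(n)\le(\log n)^{O(1)}$, or is $Z(n)=\exp\big((\log n)^{1/2+o(1)}\big)$?
\end{question}

Our argument gives no new bound for Chowla's problem. The error terms in Lemma~\ref{lem:seed} are small on most of the circle, but we have no control over the signs of their large values. It would be interesting to know whether a similar rounding can be made one-sided.

\end{document}
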